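\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tH}{\widetilde H}
\newcommand{\tS}{\widetilde{\mathcal S}}
\newcommand{\tG}{\widetilde\Gamma}

\begin{document}

\title{On maximal norms on Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the most symmetric renormings of a Hilbert space. We prove that every infinite-dimensional Hilbert space, real or complex, has an equivalent maximal norm which does not come from an inner product. Equivalently, its general linear group has maximal bounded subgroups that are not unitarizable. This answers a question of Ferenczi and Rosendal.

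The proof uses path functionals on trees of Hilbert spaces. Its main tool is an inequality between Euclidean norms which passes from the vertices to the whole tree with no loss in the constants. An example shows that maximal norms occur arbitrarily far from the Euclidean ones.
\end{abstract}

\maketitle

\section{Introduction}

A norm on a Banach space $X$ is \emph{maximal} if no equivalent norm has a strictly larger group of linear surjective isometries. Pe\l czy\'nski and Rolewicz introduced the notion in connection with Mazur's rotation problem, which asks whether a separable Banach space whose isometries act transitively on the unit sphere must be a Hilbert space; see \cite[Chapter 9]{Ro} and the survey \cite{CFR}. A bounded group $G\subset\GL(X)$ preserves the equivalent norm $\sup_{g\in G}\|gx\|$. Hence a norm is maximal exactly when its isometry group is a maximal bounded subgroup of $\GL(X)$. Such subgroups need not exist \cite{FR13}, and on $\ell_p$, $1<p<\infty$, $p\ne2$, there are bounded groups which lie in no maximal one \cite{DR}.

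On a Hilbert space every Euclidean norm is maximal. By Day \cite{Day} and Dixmier \cite{Dix}, a bounded amenable group preserves an equivalent inner product, while Ehrenpreis and Mautner \cite{EM} found bounded groups which do not. Ferenczi and Rosendal \cite[Problem 1]{FR17} asked:
\begin{quote}
\emph{Is every maximal norm on a Hilbert space Euclidean?}
\end{quote}
In search of a counterexample they obtained a structure theorem for the triangular bounded groups containing a certain non-unitarizable representation of the automorphism group of a tree. As far as we know, this is the closest earlier work, and no non-unitarizable group was known to be contained in a maximal bounded one.

We show that the answer is negative in every infinite dimension (Theorem \ref{thm:main}). In fact, every uniformly bounded representation on a Hilbert space extends, on a larger Hilbert space, to a representation inside a non-unitarizable maximal bounded group. It follows that $\GL(\ell_2)$ has infinitely many conjugacy classes of maximal bounded subgroups. We do not settle Mazur's problem itself.

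The plan is the following. Section \ref{sect:motiv} explains the idea and its sources. In Section \ref{sect:main} we state a dilation theorem and deduce the main result from it. Section \ref{sect:tree} contains the estimate on which everything rests. In Section \ref{sect:free} we iterate it to prove the dilation theorem. The last section gives an example and two open questions.

\subsection{Geometric motivation of the construction}\label{sect:motiv}

Kl\'en, Rasila and Talponen \cite{KRT} produce norms from the quasihyperbolic distance
\[
k_\Omega(x_0,x)=\inf_\gamma\int_\gamma\frac{\|dz\|}{d(z,\partial\Omega)},
\]
a cost accumulated along paths from a base point. The new norm inherits its good properties from the ambient one. To see this, they follow a geodesic, spread a displacement of its endpoint along it with a quadratic profile, and compare the costs locally. They also average competing paths. Our construction loosely resembles this scheme, in a discrete setting, although none of their theorems is needed for our main result.

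Place a Hilbert space at each vertex of a tree, and an operator $T_{uv}$ on each oriented edge. Seen from a root $r$, a family $z=(z_v)$ has the cost
\begin{equation}\label{eq:cost}
q_r(z_r)+\sum_{v\ne r}q_v(z_v-T_{v^-v}z_{v^-}),
\end{equation}
where $v^-$ precedes $v$ on the geodesic from $r$ and the $q_v$ are squares of Euclidean norms. When the root moves, the increments change only along a geodesic, so the costs seen from different roots are comparable. This is also the mechanism behind the uniformly bounded representations of Pytlik and Szwarc \cite{PS}; see \cite{Bo,Wy} for related constructions.

We want to add isometries in infinitely many rounds, as Lusky \cite{Lu} did in embedding Banach spaces into almost transitive ones. The obstacle is that the obvious comparison worsens the constants in each round, so the limit would not be a Hilbert space. We therefore look for a property which \eqref{eq:cost} inherits exactly. To each functional we attach a Euclidean norm having a little room to spare in the direction of that functional. On the tree we put the root at a centre of mass of the functional. We then spread the root towards each neighbour, with a weight quadratic in the size of the part of the functional lying on that side.

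\subsection{Preliminaries}

The scalar field $\K$ is $\mathbb R$ or $\mathbb C$. A \emph{form} on a Hilbert space $H$ is the square $q$ of an equivalent Euclidean norm. We write $q(z,w)$ for its inner product, linear in $z$, and $\|\xi\|_q$ for the dual norm of $\xi\in H^*$. The symbol $|\xi|^2$ stands for the function $z\mapsto|\xi(z)|^2$. Inequalities between functions are pointwise. Weak convergence of operators refers to the weak operator topology.

We need one fact about groups \cite[Chapter I]{Se}. Let $\tG=\Gamma*F$, where $F$ is free on generators $t_i$. The graph with vertex set $\tG/\Gamma$ and edges $\{g\Gamma,gt_i\Gamma\}$, $g\in\tG$, is a tree. The group $\tG$ acts freely on its oriented edges. With $o=\Gamma$, the edges $(o,t_i^{-1}o)$ and $(t_i^{-1}o,o)$ represent each orbit exactly once.

\section{On non-Euclidean maximal norms}\label{sect:main}

The following theorem will be proved in Section \ref{sect:free}.

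\begin{thm}\label{thm:dil}
Let $\pi$ be a representation of a group $\Gamma$ on an infinite-dimensional Hilbert space $H_0$, with $|\Gamma|\le\operatorname{dens}H_0$ and $\sup_{g}\|\pi(g)\|<M<\infty$. Then there are a Hilbert space $H\supset H_0$ of the same density, a group $G\subset\GL(H)$ and $\theta>0$ such that:
\begin{enumerate}
\item[(a)] $\|g\|\le M$ for all $g\in G$;
\item[(b)] some representation $\Gamma\to G$ leaves $H_0$ and $H_0^\perp$ invariant and restricts to $\pi$ on $H_0$;
\item[(c)] for every rank one operator $S$ on $H$ with $\|S\|\le\theta$ there are $g_j\in G$ such that $g_j\to S$ and $g_j^{-1}\to0$ weakly.
\end{enumerate}
\end{thm}

Condition (c) has two effects. It leaves no room for much larger bounded groups, and it excludes invariant inner products.

\begin{thm}\label{thm:main}
Every infinite-dimensional Hilbert space has an equivalent maximal norm which is not Euclidean. More precisely, the group $G$ of Theorem \ref{thm:dil} lies in a maximal bounded subgroup $G_{\max}$ of $\GL(H)$, and every equivalent $G_{\max}$-invariant norm is maximal and not Euclidean.
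\end{thm}

\begin{proof}
Let $N$ be an equivalent $G$-invariant norm. Since $N$ is weakly lower semicontinuous, a weak limit of $N$-isometries is an $N$-contraction. By (c) this applies to $Sz=\theta\langle z,x\rangle y$ whenever $\|x\|=\|y\|=1$. Evaluating at $x$ gives $\theta N(y)\le N(x)$, that is,
\begin{equation}\label{eq:osc}
\sup_{\|y\|=1}N(y)\le\theta^{-1}\inf_{\|x\|=1}N(x).
\end{equation}

Now let $G'\supset G$ be any bounded group. Applying \eqref{eq:osc} to the $G'$-invariant norm $N(z)=\sup_{g\in G'}\|gz\|$, we get $\|g\|\le\theta^{-1}$ for all $g\in G'$. This bound does not depend on $G'$. So the union of a chain of bounded groups containing $G$ is bounded, and Zorn's lemma provides $G_{\max}$.

Let $N$ be an equivalent $G_{\max}$-invariant norm. Its isometry group is bounded and contains $G_{\max}$, hence equals $G_{\max}$. Thus $N$ is maximal. Suppose that $N$ comes from an inner product, and let $*$ be the corresponding adjoint, which is weakly continuous. Take $S\ne0$ and $g_j$ as in (c). Then $g_j^{-1}=g_j^*\to S^*\ne0$, contrary to (c).

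For the first assertion, take $\Gamma$ trivial and note that $H$ is isometric to $H_0$.
\end{proof}

\begin{rem}
Cowie \cite{Co} showed that the isometry group determines a norm up to a scalar precisely when the norm is convex transitive. The step from (c) to \eqref{eq:osc} is a version of the easy half of this, with a constant. The point is that any constant suffices for Zorn's lemma, so we may take $\theta$ as small as we like.
\end{rem}

\section{Interlude: Pinned forms on a tree}\label{sect:tree}

Fix $\Lambda>1$. Choose $\eta$, then $\gamma\in(0,1]$, then $c$, so that
\begin{equation}\label{eq:const}
\eta=\frac1{20\Lambda},\qquad \eta(\Lambda-1-2\gamma)\ge40\gamma,\qquad c=\frac{\eta\gamma}{4\Lambda}.
\end{equation}
Every sufficiently small $\gamma$ will do. Note that $\eta\le\frac1{20}$, $c\le\frac1{80}$ and $2c^2/\eta\le\frac1{160}$.

Let $\cS$ be a nonempty set of pairs $(q,\xi)$, where $q$ is a form on $H$ and $\xi\in H^*$. We think of $q$ as pinned at $\xi$. Let $\cQ$ be the set of forms occurring in $\cS$, and put $\|\xi\|_{\cS}=\sup_{q\in\cQ}\|\xi\|_q$. A functional is \emph{short} if $\|\xi\|_\cS\le1$, that is, if $|\xi|^2\le q$ for all $q\in\cQ$. A vector $p$ is \emph{short} if $q(p)\le1/\Lambda$ for all $q\in\cQ$. We call $\cS$ a \emph{pinned family} if:
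\begin{enumerate}
\item[(P1)] $q+\gamma|\xi|^2+\gamma|\xi'|^2\le\Lambda q'$ for all $(q,\xi),(q',\xi')\in\cS$;
\item[(P2)] every short functional occurs in a pair of $\cS$, and $(q,0)\in\cS$ for every $q\in\cQ$.
\end{enumerate}
In particular, $q\le\Lambda q'$ for all $q,q'\in\cQ$. If $p$ is short and $q\in\cQ$, then the functional $q(\cdot,p)$ is short, because $|q(z,p)|^2\le q(z)/\Lambda\le q'(z)$ for all $q'\in\cQ$.

A \emph{tree of spaces} consists of a tree with vertex set $V$, a Hilbert space $H_v$ with a pinned family $\cS_v$ for each $v\in V$, and the following data for each oriented edge $(u,v)$:
\begin{itemize}
\item a pair $(e_{uv},\varphi_{uv})\in\cS_u$ with $\varphi_{uv}$ short;
\item a short vector $p_{uv}\in H_v$.
\end{itemize}
Define $T_{uv}\colon H_u\to H_v$ by $T_{uv}z=c\,\varphi_{uv}(z)p_{uv}$. Given a root $r\in V$, the \emph{increments} of $z\in\prod_vH_v$ are
\[
D^r_rz=z_r,\qquad D^r_vz=z_v-T_{v^-v}z_{v^-}\quad(v\ne r),
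\]
where $v^-$ is the neighbour of $v$ in the direction of $r$.

Pick $f_v\in\cQ_v$ and let $\tH$ be the space of all $z$ with $\sum_vf_v(D_v^rz)<\infty$. The increments determine $z$ and can be prescribed freely, so they identify $\tH$ with the $\ell_2$-sum of the spaces $(H_v,f_v)$. By (P1), the space and its topology do not depend on the $f_v$. Nor do they depend on $r$. Indeed, moving the root across an edge $(u,v)$ affects only the increments at $u$ and $v$, and for either root these two are a bounded invertible function of $(z_u,z_v)$.

\begin{thm}\label{thm:tree}
The space $\tH$ carries a pinned family $\tS$, with the same constants $\Lambda$ and $\gamma$, such that:
\begin{enumerate}
\item[(i)] $\tS$ is preserved by every automorphism of the tree of spaces;
\item[(ii)] for all $r\in V$ and $q\in\cQ_r$, some form occurring in $\tS$ is given by $q(z_r)+\sum_{v\ne r}q_v(D^r_vz)$, where each $q_v$ is a form on $H_v$.
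\end{enumerate}
\end{thm}

We first prove two lemmas about a single pinned family $\cS$. A \emph{mixture} is a finite or countable convex combination
\[
(q,A)=\sum_jw_j\,(q_j,|\xi_j|^2),\qquad (q_j,\xi_j)\in\cS.
\]
We say that it contains $(q_j,\xi_j)$ with weight $w_j$. By (P1) the series converge and $q$ is a form.

\begin{lem}\label{lem:mix}
Any two mixtures satisfy $\Lambda q'-q\ge\gamma(A+A')$. If both contain a pair $(e,\varphi)$, with $\varphi$ short and with weight at least $w$, then
\[
\Lambda q'-q\ge\gamma(A+A')+40\gamma\,\frac w\eta\,e.
\]
\end{lem}

\begin{proof}
For the first claim, average (P1) with respect to the product of the two systems of weights. For the second, write $(q,A)=w(e,|\varphi|^2)+(1-w)(q_1,A_1)$, and likewise for $(q',A')$. The first claim, applied to the remaining parts, gives
\[
\Lambda q'-q-\gamma(A+A')\ge w(\Lambda-1)e-2w\gamma|\varphi|^2\ge w(\Lambda-1-2\gamma)e.
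\]
Now use \eqref{eq:const}.
\end{proof}

\begin{lem}\label{lem:entry}
Let $(f,\xi),(e,\varphi)\in\cS$ and let $p$ be a short vector. There is a mixture $(q,A)$ which contains $(f,\xi)$ with weight $1-2\eta$ and $(e,\varphi)$ with weight $\eta$, and satisfies
\begin{equation}\label{eq:entry}
A\ge(1-2\eta)|\xi|^2+\eta|\varphi|^2+\eta\,|q(\cdot,p)|^2.
\end{equation}
\end{lem}

\begin{proof}
Put $f_0=((1-2\eta)f+\eta e)/(1-\eta)$. For $j\ge1$ define recursively $\xi_j=f_{j-1}(\cdot,p)$. This functional is short, so by (P2) we can choose $f_j$ with $(f_j,\xi_j)\in\cS$. With $w_j=(1-\eta)\eta^j$, let
\[
q=\sum_{j\ge0}w_jf_j,\qquad A=(1-2\eta)|\xi|^2+\eta|\varphi|^2+\sum_{j\ge1}w_j|\xi_j|^2.
\]
This is a mixture with the required weights. Since $q(\cdot,p)=\sum_{j\ge0}w_j\xi_{j+1}$, convexity gives
\[
\eta\,|q(\cdot,p)|^2\le\sum_{j\ge0}\eta w_j|\xi_{j+1}|^2=\sum_{j\ge1}w_j|\xi_j|^2.\qedhere
\]
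\end{proof}

Any mixture with the properties stated in Lemma \ref{lem:entry} will be called an \emph{entry mixture} for $(f,\xi)$, $(e,\varphi)$ and $p$.

\begin{proof}[Proof of Theorem \ref{thm:tree}]
\emph{Step 1. Definition of $\tS$.}
For each root $r$, a functional $\xi\in\tH^*$ has a unique expansion $\xi(z)=\sum_v\xi^r_v(D_v^rz)$ with $\xi_v^r\in H_v^*$. The masses $m^r_v=\|\xi_v^r\|_{\cS_v}^2$ are summable. For a neighbour $u$ of $r$, let $\mu(r,u)$ be the sum of $m_v^r$ over all $v$ whose geodesic from $r$ contains $u$. Put
\[
x=\sum_{v\ne r}m_v^r=\sum_{u\sim r}\mu(r,u).
\]
We call $r$ a \emph{centre} of $\xi$ if
\begin{equation}\label{eq:centre}
m_r^r+\tfrac{10}{11}x\le1\qquad\text{and}\qquad\mu(r,u)\le\tfrac35\quad\text{for all }u\sim r.
\end{equation}

Suppose that $r$ is a centre of $\xi$. Write $\xi_v^r=\sqrt{m_v^r}\,\hat\xi_v$ with $\hat\xi_v$ short, taking $\hat\xi_v=0$ if $m_v^r=0$. Choose $f_v$ with $(f_v,\hat\xi_v)\in\cS_v$. At the root take the mixture
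\begin{equation}\label{eq:root}
(q_r,A_r)=(1-\eta x)\,(f_r,|\hat\xi_r|^2)+\sum_{u\sim r}\eta\,\mu(r,u)\,(e_{ru},|\varphi_{ru}|^2).
\end{equation}
At each $v\ne r$ take an entry mixture $(q_v,A_v)$ for $(f_v,\hat\xi_v)$, $(e_{vv^-},\varphi_{vv^-})$ and $p_{v^-v}$. Then
\[
Q(z)=\sum_vq_v(D_v^rz)
\]
is a form on $\tH$. Let $\tS$ consist of all pairs $(Q,\xi)$ and $(Q,0)$ obtained in this way, for all possible choices. The definition involves only the tree of spaces, which gives (i). For $\xi=0$ every vertex is a centre, the $f_v\in\cQ_v$ are arbitrary, and $q_r=f_r$. This gives (ii).

\smallskip
\emph{Step 2. Property (P2).}
Let $\xi$ be short for $\tS$. We must find a centre of $\xi$. Fix any root $r$ and any $f_v\in\cQ_v$, and consider a form $Q$ built from them for the zero functional. It has $q_r=f_r$, and $q_v\le(1-2\eta)f_v+2\eta\Lambda f_v\le\frac{11}{10}f_v$ for $v\ne r$. Hence
\[
1\ge\|\xi\|_Q^2=\sum_v\|\xi^r_v\|^2_{q_v}\ge\|\xi_r^r\|_{f_r}^2+\tfrac{10}{11}\sum_{v\ne r}\|\xi_v^r\|_{f_v}^2.
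\]
Taking the supremum over the $f_v$, we see that the first condition in \eqref{eq:centre} holds at every root. In particular, $\sum_vm_v^r\le\frac{11}{10}$.

Let $u,v$ be adjacent. Comparing the two expansions of $\xi$ gives $\xi_w^v=\xi_w^u$ for $w\ne u,v$, and $\xi_u^v=\xi_u^u-\xi_v^u\circ T_{uv}$. Therefore
\[
m_u^v\le\bigl(\sqrt{m_u^u}+c\sqrt{m_v^u}\,\bigr)^2\le m_u^u+2c\,(m_u^u+m_v^u),
\]
and so
\[
\mu(u,v)+\mu(v,u)=m_u^v+\sum_{w\ne u}m_w^u\le\tfrac{11}{10}(1+2c)<\tfrac65.
\]
If $\xi$ had no centre, we could find a walk $u_0,u_1,\dots$ with $\mu(u_i,u_{i+1})>\frac35$ for all $i$. By the last inequality the walk never turns back, so it is a ray. The masses for the roots $u_0$ and $u_i$ agree outside $\{u_0,\dots,u_i\}$. Thus $\mu(u_i,u_{i+1})$ is the sum of $m_w^{u_0}$ over the subtree beginning at $u_{i+1}$. These subtrees decrease to the empty set, so the sums tend to $0$, a contradiction.

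\smallskip
\emph{Step 3. Comparison along a geodesic.}
It suffices to prove (P1) for two pairs $(Q,\xi)$ and $(Q',\xi')$ built from centres $r$ and $r'$. Objects belonging to the second pair carry a prime. Let $r=v_0,\dots,v_n=r'$ be the geodesic, and write the subscript $i$ for $v_i$. Put $\mu=\mu(r,v_1)$ if $n\ge1$ and $\mu=0$ if $n=0$. Define $\mu'$ symmetrically, using $\xi'$ and the root $r'$. Fix $z\in\tH$.

A vertex $v$ off the geodesic has the same predecessor $v^-$ for both roots, and hence the same increment $y_v=D_v^rz=D_v^{r'}z$. Both mixtures at $v$ contain $(e_{vv^-},\varphi_{vv^-})$ with weight $\eta$. Since $\hat\xi_v$ and $\hat\xi'_v$ are short, Lemma \ref{lem:mix} gives
\begin{equation}\label{eq:off}
(\Lambda q_v'-q_v)(y_v)\ge40\gamma\,e_{vv^-}(y_v)\ge20\gamma\bigl(|\hat\xi_v(y_v)|^2+|\hat\xi'_v(y_v)|^2\bigr).
\end{equation}

We turn to the geodesic. For $1\le i\le n$ put $p_i=p_{v_{i-1}v_i}$, $p_i'=p_{v_iv_{i-1}}$ and
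\begin{align*}
s_i&=\varphi_{v_{i-1}v_i}(z_{i-1}),&\tau_i&=q_i(z_i,p_i),\\
s_i'&=\varphi_{v_iv_{i-1}}(z_i),&\tau_i'&=q'_{i-1}(z_{i-1},p_i').
\end{align*}
Then $D_i^rz=z_i-cs_ip_i$ and $D_{i-1}^{r'}z=z_{i-1}-cs_i'p_i'$. Expanding the squares, and using that $p_i,p_i'$ are short, we get
\begin{equation}\label{eq:err}
\begin{aligned}
|q_i(D_i^rz)-q_i(z_i)|&\le2c\,(|s_i|^2+|\tau_i|^2),\\
|q'_{i-1}(D_{i-1}^{r'}z)-q'_{i-1}(z_{i-1})|&\le2c\,(|s_i'|^2+|\tau_i'|^2).
\end{aligned}
\end{equation}
There is no error at the roots, since $D^r_0z=z_0$ and $D_n^{r'}z=z_n$.

By Lemma \ref{lem:mix},
\begin{equation}\label{eq:on}
(\Lambda q_i'-q_i)(z_i)\ge\gamma\,(A_i+A_i')(z_i),\qquad0\le i\le n.
\end{equation}
If $n\ge1$, both mixtures at $v_0$ contain $(e_{v_0v_1},\varphi_{v_0v_1})$ with weight at least $\eta\mu$. So for $i=0$ we may add $40\gamma\mu|\hat\xi_0(z_0)|^2$ to the right side of \eqref{eq:on}. In the same way, for $i=n$ we may add $40\gamma\mu'|\hat\xi'_n(z_n)|^2$. By \eqref{eq:root},
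\[
A_0\ge(1-\eta x)|\hat\xi_0|^2,\qquad A'_n\ge(1-\eta x')|\hat\xi'_n|^2.
\]
By \eqref{eq:entry}, for $1\le i\le n$,
\begin{align*}
A_i(z_i)&\ge\tfrac9{10}|\hat\xi_i(z_i)|^2+\eta|s_i'|^2+\eta|\tau_i|^2,\\
A'_{i-1}(z_{i-1})&\ge\tfrac9{10}|\hat\xi'_{i-1}(z_{i-1})|^2+\eta|s_i|^2+\eta|\tau'_i|^2.
\end{align*}

Now add \eqref{eq:off} and \eqref{eq:on} over all vertices. Since $2\Lambda c=\eta\gamma/2$, the errors \eqref{eq:err} use up at most half of the terms involving $s_i,s_i',\tau_i,\tau_i'$. We obtain
\begin{equation}\label{eq:gain}
\Lambda Q'(z)-Q(z)\ge\gamma\,(E+E'),
\end{equation}
where
\begin{multline*}
E=(1-\eta x+40\mu)\,|\hat\xi_0(z_0)|^2\\
+\sum_{i=1}^n\Bigl(\tfrac9{10}|\hat\xi_i(z_i)|^2+\tfrac\eta2|s_i|^2\Bigr)+20\sum_{v\text{ off}}|\hat\xi_v(y_v)|^2,
\end{multline*}
and $E'$ is the same expression with the roles of the two pairs exchanged.

\smallskip
\emph{Step 4. Property (P1).}
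By \eqref{eq:gain} and symmetry, it remains to show that $|\xi(z)|^2\le E$. Writing $m_v=m_v^r$, we have
\[
\xi(z)=\sqrt{m_0}\,\hat\xi_0(z_0)+\sum_{i=1}^n\sqrt{m_i}\,\bigl(\hat\xi_i(z_i)-cs_i\hat\xi_i(p_i)\bigr)+\sum_{v\text{ off}}\sqrt{m_v}\,\hat\xi_v(y_v).
\]
Here $|\hat\xi_i(p_i)|\le1$, $\sum_{i=1}^nm_i\le\mu$ and $\sum_{v\text{ off}}m_v\le x$. The Cauchy--Schwarz inequality gives $|\xi(z)|^2\le\kappa E$ with
\[
\kappa=\frac{m_0}{1-\eta x+40\mu}+\Bigl(\frac{10}9+\frac{2c^2}\eta\Bigr)\mu+\frac x{20}.
\]
By \eqref{eq:centre}, $x\le\frac{11}{10}$ and $m_0\le1-\frac{10}{11}x\le(1-\eta x)(1-\frac x2)$. Also $1-\eta x+40\mu\ge(1-\eta x)(1+40\mu)$. Consequently
\[
\kappa\le\frac{1-x/2}{1+40\mu}+\frac65\mu+\frac x{20}.
\]
The right side is convex in $\mu$, and $0\le\mu\le\frac35$. At $\mu=0$ it is at most $1$. At $\mu=\frac35$ it is at most $\frac1{25}+\frac{18}{25}+\frac{11}{200}<1$. Thus $\kappa\le1$, and (P1) follows.
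\end{proof}

\section{Free products as a renorming technique}\label{sect:free}

A representation $\pi$ \emph{preserves} $\cS$ if $(q\circ\pi(g),\xi\circ\pi(g))\in\cS$ for all $(q,\xi)\in\cS$ and all $g$. In that case (P1) shows that every $\pi(g)$ has norm at most $\sqrt\Lambda$ with respect to every $q\in\cQ$.

\begin{prop}\label{prop:step}
Let a representation $\pi$ of $\Gamma$ on $H$ preserve a pinned family $\cS$, and let $q\in\cQ$. Let $(S_i)_{i\in I}$ be rank one operators on $(H,q)$ of norm at most $\theta=c\Lambda^{-3/2}$, and let $\tG=\Gamma*F$, where $F$ is free on $(t_i)_{i\in I}$. Then there are a Hilbert space $(\tH,Q)$ containing $(H,q)$ isometrically and a representation $\tilde\pi$ of $\tG$ on $\tH$ such that:
\begin{enumerate}
\item[(i)] $\tilde\pi$ preserves a pinned family in which $Q$ occurs;
\item[(ii)] $\tilde\pi(\Gamma)$ commutes with the orthogonal projection $P$ onto $H$, and restricts to $\pi$ on $H$;
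\item[(iii)] $P\tilde\pi(t_i)h=S_ih$ and $P\tilde\pi(t_i^{-1})h=0$ for all $h\in H$ and $i\in I$.
\end{enumerate}
The density of $\tH$ is at most $\max\{\operatorname{dens}H,|\Gamma|,|I|\}$.
\end{prop}

\begin{proof}
Write $S_i=c\,\varphi_i(\cdot)p_i$ with $\|\varphi_i\|_q\le\Lambda^{-1/2}$ and $q(p_i)\le\Lambda^{-2}$. By (P1), $\varphi_i$ and $p_i$ are short.

We use the tree $V=\tG/\Gamma$. For $v\in V$ let $H_v$ consist of the symbols $[g,h]$ with $g\in v$ and $h\in H$, where $[g\sigma,h]=[g,\pi(\sigma)h]$ for $\sigma\in\Gamma$. The formula $g'[g,h]=[g'g,h]$ defines linear isomorphisms $H_v\to H_{g'v}$. We identify $H_o$ with $H$. Transporting $\cS$ by any $g\in v$ gives a pinned family $\cS_v$ on $H_v$. It does not depend on $g$, because $\pi$ preserves $\cS$.

To the edge $(o,t_i^{-1}o)$ assign a pair $(e_i,\varphi_i)\in\cS$ and the vector $t_i^{-1}p_i$. To the reverse edge assign the zero functional, paired with any available form, and the zero vector. Since $\tG$ acts freely on oriented edges, these data extend uniquely to an invariant tree of spaces. Its operators satisfy
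\[
T_{o,\,t_i^{-1}o}=t_i^{-1}S_i,\qquad T_{o,\,t_io}=0,
\]
the latter because $(o,t_io)$ is the translate of $(t_i^{-1}o,o)$ by $t_i$.

Let $\tG$ act on $\tH$ by $(\tilde\pi(g)z)_{gv}=gz_v$. By Theorem \ref{thm:tree} this action preserves the pinned family $\tS$, and $\tS$ contains a form
\[
Q(z)=q(z_o)+\sum_{v\ne o}q_v(D^o_vz).
\]
Identify $h\in H$ with the element $Jh\in\tH$ whose increments for the root $o$ are $h$ at $o$ and zero elsewhere. This embedding is isometric, and the orthogonal projection is $Pz=z_o$. Since $\Gamma$ fixes $o$, we have (ii). Finally,
\begin{align*}
P\tilde\pi(t_i)Jh&=t_i\,(Jh)_{t_i^{-1}o}=t_i\,T_{o,\,t_i^{-1}o}h=S_ih,\\
P\tilde\pi(t_i^{-1})Jh&=t_i^{-1}(Jh)_{t_io}=t_i^{-1}T_{o,\,t_io}h=0.
\end{align*}
The density bound holds because $\tH$ is an $\ell_2$-sum of $|V|$ copies of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dil}]
Put $\Lambda=M^2$ and $M_0=\sup_g\|\pi(g)\|$. Choose the constants in \eqref{eq:const} so that also $M_0^2+2\gamma\le\Lambda$. Let $\cQ_0=\{\|\pi(g)\,\cdot\,\|^2:g\in\Gamma\}$, and let $\cS_0$ consist of all $(q,\xi)$ with $q\in\cQ_0$ and $\xi$ short. Any two of these forms satisfy $q\le M_0^2q'$. Hence $\cS_0$ is a pinned family, and $\pi$ preserves it.

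Start from $\Gamma_0=\Gamma$ and $q_0=\|\cdot\|^2$, and apply Proposition \ref{prop:step} repeatedly. At stage $n$ use a norm dense set of rank one operators of norm at most $\theta$ on $(H_n,q_n)$, of cardinality $\operatorname{dens}H_0$. We obtain isometric inclusions $H_0\subset H_1\subset\cdots$ of spaces of equal density, groups $\Gamma_0\subset\Gamma_1\subset\cdots$, and compatible representations of $\Gamma_n$ on $H_n$. All of them are bounded by $\sqrt\Lambda=M$, since the constants never change.

Let $H$ be the completion of $\bigcup_nH_n$. The representations extend to a representation of $\bigcup_n\Gamma_n$ on $H$. Its image $G$ satisfies (a), and (b) follows from part (ii) of the proposition.

Let $P_n$ be the orthogonal projection of $H$ onto $H_n$, and let $S$ be as in (c). Since $P_n\to I$ strongly and $S$ has rank one, $\|P_nSP_n-S\|\to0$. By part (iii) of the proposition there are $g_n\in G$ with
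\[
\|P_ng_nP_n-S\|\to0,\qquad P_ng_n^{-1}P_n=0.
\]
Both $(g_n)$ and $(g_n^{-1})$ are bounded sequences. Testing on vectors from $\bigcup_mH_m$, we conclude that $g_n\to S$ and $g_n^{-1}\to0$ weakly.
\end{proof}

\begin{rem}
The norms in Theorem \ref{thm:main} can be made smooth by the quasihyperbolic construction itself. By \cite[Proposition 2.3]{BFGM}, $G_{\max}$ preserves an equivalent uniformly smooth norm. Take it as the ambient norm, and let $\Omega$ be the open unit ball of a $G_{\max}$-invariant norm $N$. According to \cite[Section 4]{KRT}, the Minkowski functionals of the quasihyperbolic balls centred at $0$ are uniformly smooth norms which approximate $N$ as the radius grows. Every element of $G_{\max}$ preserves $k_\Omega$, so all these norms are maximal and not Euclidean.
\end{rem}

\section{Maximal norms far from the Euclidean ones}

Part (b) of Theorem \ref{thm:dil} allows us to plant an obstruction in advance. We use a one-sided variant of the representations in \cite{PS}.

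\begin{example}\label{ex:far}
For each $\lambda\in(0,1)$ there is a uniformly bounded representation of a countable free group on a separable Hilbert space $H_0$ such that every equivalent invariant norm has Banach--Mazur distance at least $\frac\lambda\pi\log\frac1{1-\lambda}$ from Hilbert space.
\end{example}

\begin{proof}
Let $\Gamma$ be free on $t_1,t_2,\dots$, with identity $o$. On its Cayley tree put a copy of $\K$ at each vertex, and let $T_{g,\,gt_n^{-1}}=\lambda$ and $T_{g,\,gt_n}=0$. Define increments as before. Let $H_0$ be the space of $z\colon\Gamma\to\K$ with $\|z\|^2=\sum_v|D^o_vz|^2<\infty$, and let $(gz)_v=z_{g^{-1}v}$.

The increments for two roots agree off the geodesic joining them. On the geodesic, either list of increments arises from the list of values by an operator $I-W$, where $W$ is a weighted shift of norm at most $\lambda$. Hence $\|g\|\le(1+\lambda)/(1-\lambda)$ for all $g\in\Gamma$.

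Put $\phi(z)=z_o$. Let $u_v=\lambda^k$ if $v$ is a product of $k\ge0$ inverses of generators, and $u_v=0$ otherwise. Then $u\in H_0$, since its only nonzero increment is at $o$. For fixed $v$ and large $n$, the number $(t_nz)_v=z_{t_n^{-1}v}$ equals $\lambda\phi(z)u_v$ plus a combination of $|v|+1$ increments of $z$ in the branch beginning at $t_n^{-1}$, with coefficients in $[0,1]$. These increments tend to $0$ as $n\to\infty$. The evaluations span a dense subspace of $H_0^*$, so $t_n\to\lambda\phi(\cdot)u$ weakly.

Let $N$ be an equivalent invariant norm. The weak limit above is an $N$-contraction, so $N(u)N^*(\phi)\le1/\lambda$. Suppose that $N\le|\cdot|\le RN$ for a Euclidean norm $|\cdot|$. Then the matrix
\[
k_{ij}=(\phi\circ t_1^{-i})(t_1^ju),\qquad i,j\in\mathbb Z,
\]
has the form $\langle b_j,a_i\rangle$ with $\sup_i|a_i|\,\sup_j|b_j|\le R/\lambda$. It is therefore a Schur multiplier of norm at most $R/\lambda$.

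Now $k_{ij}=\lambda^{j-i}$ for $j\ge i$, and $k_{ij}=0$ otherwise. Multiply it entrywise by the Hilbert matrix $(1/(j-i))_{i\ne j}$, which has norm $\pi$. The result is a convolution operator on $\ell_2(\mathbb Z)$ with nonnegative kernel, and its norm is $\sum_{k\ge1}\lambda^k/k$. Thus $\log\frac1{1-\lambda}\le\pi R/\lambda$.
\end{proof}

\begin{cor}
On every infinite-dimensional Hilbert space $H$ there are equivalent maximal norms at arbitrarily large Banach--Mazur distance from $H$. The group $\GL(H)$ has infinitely many conjugacy classes of maximal bounded subgroups.
\end{cor}

\begin{proof}
Apply Theorems \ref{thm:dil} and \ref{thm:main} to the representation of Example \ref{ex:far}, adding a trivial summand to reach the required density. Every equivalent $G_{\max}$-invariant norm restricts to an invariant norm on the space of the example. So its distance from Hilbert space is at least $\frac\lambda\pi\log\frac1{1-\lambda}$, which tends to infinity as $\lambda\to1$.

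If two bounded groups are conjugate, then each invariant norm of one is isometric to an invariant norm of the other. Choosing $\lambda$ recursively, so that the lower bound exceeds the distances of the norms already constructed, we obtain pairwise non-conjugate maximal groups.
\end{proof}

Two questions remain open here. First, Theorem \ref{thm:dil} enlarges the space, so it does not decide whether every bounded subgroup of $\GL(\ell_2)$ lies in a maximal one; this is also asked in \cite{FR17}. Second, our groups are transitive only in a weak sense: for unit vectors $x,y$, the vector $\theta y$ lies in the weak closure of the orbit of $x$. The smallness of $\theta$ is essential in \eqref{eq:gain}. We do not know whether a Hilbert space has an equivalent almost transitive norm which is not Euclidean.

\end{document}
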